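\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Polynomial corners in sparse product sets]{Polynomial corners in arbitrary sparse product sets and in the primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

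\begin{abstract}
Let $k_1,\dots,k_n$ be distinct positive integers and let $X_1,\dots,X_n$ be any subsets of $\{1,\dots,N\}$ of density at least $\exp(-(\log N)^c)$. We show that for large $N$, every subset of $X_1\times\dots\times X_n$ of relative density at least $(\log N)^{-c}$ contains a configuration $x$, $x+d^{k_1}\ve_1,\dots,x+d^{k_n}\ve_n$. No pseudorandomness is assumed, and the bound has the same shape as the one known for the full grid. If the $X_i$ obey an upper bound of Brun--Titchmarsh type, then there is also a popular difference, with an exponential threshold. In particular, the multidimensional nonlinear Roth theorem of Peluse, Prendiville and Shao holds in the primes, in its popular form and in every dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Fix $n\geq2$ and integers $1\leq k_1<\dots<k_n=k$. A \emph{polynomial corner} is a subset of $\Z^n$ of the form
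\begin{equation}\label{eq:config}
x,\quad x+d^{k_1}\ve_1,\quad\dots,\quad x+d^{k_n}\ve_n\qquad\text{with } d\geq1 .
\end{equation}
The theorem of Bergelson and Leibman \cite{BL} finds such a corner in every dense set. Peluse, Prendiville and Shao \cite{PPS} showed that density $(\log N)^{-c}$ is enough when $n=2$ and $(k_1,k_2)=(1,2)$, and Guo, Miao and Zhan \cite{GMZ} extended this to all the configurations \eqref{eq:config}. We prove that a bound of the same shape holds \emph{relative to every Cartesian product} of quasipolynomial density. All constants may depend on $k_1,\dots,k_n$.

\begin{theorem}[Density bound in an arbitrary product]\label{thm:density}
There exists $c>0$ with the following property. Let $X_1,\dots,X_n$ be subsets of $[N]:=\{1,\dots,N\}$ with $|X_i|\geq N\exp(-(\log N)^c)$. If $A\subset X_1\times\dots\times X_n$ contains no configuration \eqref{eq:config}, then
$$
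|A|=O\bigl(|X_1|\cdots|X_n|/(\log N)^{c}\bigr).
$$
\end{theorem}

Relative Szemer\'edi theorems usually require asymptotics for many correlations of the ambient set, or of a majorant for it. Here only the sizes of the $X_i$ matter. We deduce Theorem \ref{thm:density} from the next result, whose hypothesis \eqref{eq:sieve} is one-sided and involves no correlations.

\begin{theorem}[Popular difference in a sparse product]\label{thm:popular}
There exists $C\geq 1$ with the following property. Let $H\geq C$, $M\geq\exp(H^C)$ and $N_i\geq M^{k_i}$ be integers. Let $X_i\subset[N_i]$ have density $\xi_i\geq\exp(-H)$, and suppose that
\begin{equation}\label{eq:sieve}
|X_i\cap J|\leq H\xi_i|J|
\end{equation}
for every progression $J\subset\Z$ of difference at most $\exp(H^C)$ and length at least $M^{k_i}\exp(-H^C)$. If $A\subset X_1\times\dots\times X_n$ has relative density $\delta$, then there exists $d\in[M]$ such that
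$$
\#\{x\in A: x+d^{k_i}\ve_i\in A\text{ for all }i\}\geq\bigl(\delta^{n+1}-H^{-1}\bigr)\prod_i\xi_i^2N_i .
$$
\end{theorem}

The main term is the count predicted by a random model. Taking $X_i=[N]$ recovers the popular difference theorem of \cite{PPS}, including its threshold $N\geq\exp(\eps^{-O(1)})$ for an error $\eps$. For the primes, \eqref{eq:sieve} follows from the Brun--Titchmarsh inequality.

\begin{corollary}[Popular difference in the primes]\label{cor:primes}
There exists $c>0$ such that the following holds for large $N$. Let $\mathbb P_N$ be the set of primes up to $N$, and let $A\subset\mathbb P_N^n$ have relative density $\delta$. Then there exists $d\geq1$ such that
$$
\#\{x\in A: x+d^{k_i}\ve_i\in A\text{ for all }i\}\geq\bigl(\delta^{n+1}-(\log N)^{-c}\bigr)\frac{N^n}{(\log N)^{2n}} .
$$
\end{corollary}

These results rest on a relative form of the inverse theorem for \eqref{eq:config}. It says that unbounded functions may be replaced by their averages on certain long progressions. Write $B(M):=\prod_i[M^{k_i}]$.

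\begin{theorem}[Relative inverse theorem]\label{thm:relative}
There exists $c>0$ such that the following holds for every sufficiently large integer $K$ and every integer $H$ that is sufficiently large in terms of $K$. Put
$$
P:=H^K,\qquad W:=\prod_{p\leq P}p^{H^2},
$$
and let $M\geq\exp(P^5)$ be a multiple of $W^2$. Let $\mu_i:\Z\to[0,\exp(H)]$ satisfy
\begin{equation}\label{eq:spread}
\E_{y\in J}\,\mu_i(y)\leq H
\end{equation}
for every progression $J$ of difference at most $\exp(P^4)$ and length at least $M^{k_i}\exp(-P^4)$, and put $\mu(x):=\prod_i\mu_i(x_i)$. Let $g_i:\Z^n\to\C$ satisfy $|g_i(x)|\leq\mu_i(x_i)$. Then
\begin{equation}\label{eq:relative}
\E_{x\in B(M)}\,\mu(x)\Bigl|\E_{d\in[M]}\Bigl(\prod_ig_i(x+d^{k_i}\ve_i)-\prod_ig_i^\flat(x+d^{k_i}\ve_i)\Bigr)\Bigr|\leq P^{-c}.
\end{equation}
Here $g_i^\flat$ is obtained from $g_i$ by averaging the $i$th variable over its \emph{cell}. The cells are the intersections of the intervals $\bigl(a(M/W)^{k_i},(a+1)(M/W)^{k_i}\bigr]$, $a\in\Z$, with the residue classes modulo $W^{k_i}$.
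\end{theorem}

The point is that $\log W$ is polynomial in $H$. A direct application of the dense inverse theorem would need $W$ to be divisible by all integers up to $\exp(O(H))$, which is exponentially worse.

\begin{remark}[What we do not prove]
We use the scaling symmetry of monomials, and we do not treat general polynomials of distinct degrees. We also use the product structure of the ambient set in an essential way. In particular, we do not improve the known bounds for general subsets of $[N]^n$.
\end{remark}

\subsection{Previous work}

\subsubsection{Bounds in the dense setting}
Effective results for polynomials of distinct degrees begin with Peluse and Prendiville \cite{PP} and Peluse \cite{Pel}. In higher dimensions, a qualitative popular difference theorem was proved in the ergodic setting by Chu, Frantzikinakis and Host \cite{CFH}. The quantitative theorems in \cite{PPS,GMZ} depend on an inverse theorem with polynomial bounds. This was proved for the exponents $(1,2)$ in \cite{PPS}, and in general by Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}. It is the one deep result that we use, and we use it as a black box.

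\subsubsection{Sparse ambient sets}
The relative Szemer\'edi theorems of Green and Tao \cite{GT} and of Conlon, Fox and Zhao \cite{CFZ} assume a linear forms condition. Tao and Ziegler \cite{TZ1} used a polynomial version of this condition to find polynomial progressions in the primes. The linear multidimensional theorem in the primes is due to Cook, Magyar and Titichetrakun \cite{CMT} and to Tao and Ziegler \cite{TZ2}. Fox and Zhao \cite{FZ} gave a short proof, and noted that a polynomial version would follow from a form of the Bateman--Horn conjecture. Lott, Magyar, Petridis and Pintz \cite{LMPP} found polynomial configurations, subject to a non-degeneracy condition, in subsets of the prime lattice of positive relative density. We know of no earlier polylogarithmic bound, or popular difference theorem, for \eqref{eq:config} in the primes.

A quasipolynomial density bound automatically gives a statement like Theorem \ref{thm:density}. Such bounds are available for square differences \cite{GS} and for linear corners in the plane \cite{JLLOS}, for example. We reach Theorem \ref{thm:density} in every dimension without one.

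\section{An outline of our argument}\label{sec:outline}

This section is informal and is not used in the proofs.

The dense inverse theorem lets us replace each fibre of $g_i$ by its projection to rational frequencies of denominator at most $\exp(O(H))$. The cells absorb the primes up to $P$. This separation of small and large primes goes back to Ionescu and Wainger \cite{IW}. As in \cite{KMT}, we then regard $d$ as a random element $u$ of a product of rings $\Z/p^{H^2}\Z$. It remains to show that the terms with denominators of size about $Q\geq P$ contribute at most $Q^{-c}$. The dense theorem gives this with a loss of $\exp(O(H))$, and we can afford only a tiny power of $Q$.

One source of loss is the size of the functions $g_i$. This is removed by a level-$d$ inequality for global functions, an idea from \cite{KLLM,KLM} that Green and Sawhney \cite{GS} introduced to arithmetic problems. A crude form is enough, and we prove it from scratch.

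The serious source of loss is the weight $\mu(x)$. The fibre of $g_i$ depends in an arbitrary way on all the other coordinates, so $\mu$ cannot be projected to the major arcs. We distinguish two cases.

Suppose first that a single choice of denominators contributes a lot at $x$. If these denominators do not depend on $x$, then we pick a random element of $X_i$ in each residue class and obtain a dense problem. If they vary along some direction, then we multiply together the correlations at several points of a line in that direction. This gives a correlation of the same kind with one function fewer, and we use induction.

Suppose instead that the contribution at $x$ is made of many tiny terms. We show that after a few primes are set aside, the others can be split at random into $H$ disjoint classes so that the product of the contributions of the classes is large. By the Chinese remainder theorem, this product is again a corner average, now with denominators of size $Q^{\Omega(H)}$. The dense theorem then saves $Q^{\Omega(H)}$, which pays for $\mu$.

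In both cases the primes to be set aside are found by the maximisation argument used to produce spread families in work on sunflowers \cite{ALWZ}.

\subsection{Paper organisation}
In \S\ref{sec:smoothing} we put the dense inverse theorem in the form we need, and in \S\ref{sec:level} we prove the level-$d$ inequality. The two cases above occupy \S\ref{sec:single} and \S\ref{sec:many}. Theorem \ref{thm:relative} is proved in \S\ref{sec:relative}, Theorem \ref{thm:popular} and Corollary \ref{cor:primes} in \S\ref{sec:popular}, and Theorem \ref{thm:density} in \S\ref{sec:density}. General notation is listed in Appendix \ref{sec:notation}.

\section{Smoothing estimates in the dense setting}\label{sec:smoothing}

We quote \cite[Theorem 3.3]{GMZ}, which is a special case of \cite[Theorem 4.14]{KMPWW}.

\begin{theorem}[Dense inverse theorem]\label{thm:dense}
There exists $C$ with the following property. Let $0<\delta<1/10$ and $N\geq\delta^{-C}$, and let $f_0,\dots,f_n:\Z^n\to\C$ be 1-bounded with
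$$
\Bigl|\E_{x\in B(N)}\E_{d\in[N]}f_0(x)\prod_{i=1}^nf_i(x+d^{k_i}\ve_i)\Bigr|\geq\delta.
$$
Then there exists $q\leq\delta^{-C}$ such that for all $j\in[n]$ and all integers $1\leq L\leq\delta^CN$,
$$
\E_{x_{-j}}\bigl\|\E\bigl(f_j(x_{-j},\cdot)1_{[2N^{k_j}]}\mid\mathcal B\bigr)\bigr\|_{\ell^2(\Z)}^2\geq\delta^CN^{k_j}.
$$
Here $x_{-j}$ ranges over $\prod_{i\neq j}[N^{k_i}]$, and $\mathcal B$ is the partition of $\Z$ generated by the residue classes modulo $q^{k_j}$ and the intervals $(a(qL)^{k_j},(a+1)(qL)^{k_j}]$.
\end{theorem}

Take $L=\lfloor\delta^CN\rfloor$, select an atom on which the conditional expectation is large, and expand its congruence condition in characters. After enlarging $C$, we find for each $j$ some $x_{-j}$, an interval $J\subset[2N^{k_j}]$ and a rational $\theta$ of denominator at most $\delta^{-C}$ with
\begin{equation}\label{eq:dense}
\Bigl|\sum_{y\in J}f_j(x_{-j},y)e(\theta y)\Bigr|\geq\delta^CN^{k_j}.
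\end{equation}

\begin{lemma}[Smoothing for unbounded functions]\label{lem:smoothing}
There are an even integer $s_0\geq2n$ and $c_0\in(0,1)$ with the following property. Let $1\leq D\leq N$, and suppose that $\E_{y\in[2N^{k_i}]}|f_i(x_{-i},y)|^{s_0}\leq1$ for all $i$ and $x_{-i}$. Suppose also that for some $j$, the left side of \eqref{eq:dense} is at most $N^{k_j}/D$ for all $x_{-j}$, all intervals $J\subset[2N^{k_j}]$ and all $\theta$ of denominator at most $D$. Then
$$
\Bigl\|\E_{d\in[N]}\prod_if_i(x+d^{k_i}\ve_i)\Bigr\|_{L^2(x\in B(N))}\ll D^{-c_0}.
$$
\end{lemma}

\begin{proof}
By H\"older's inequality the norm is $O(1)$, so we may assume that $D$ is large. Put $\delta:=D^{-1/(2C)}$, $T:=\delta^{-1/(4n)}$ and $f_i':=f_i1_{|f_i|\leq T}$. If $s_0$ is large enough, then every fibre of $f_i-f_i'$ has $L^{2n}$-norm at most $1/D$. The exponential sums of $f_j'/T$ are therefore at most $3N^{k_j}/D$, and \eqref{eq:dense} fails. Taking $f_0$ to be a suitable phase, we see that the average formed with the $f_i'$ has $L^1$-norm at most $T^n\delta$. It is bounded by $T^n$, so its $L^2$-norm is at most $T^n\delta^{1/2}=\delta^{1/4}$. By H\"older's inequality, replacing the $f_i'$ by the $f_i$ costs $O(1/D)$.
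\end{proof}

From now until the end of \S\ref{sec:relative}, the quantities $K,H,P,W,M$ and $\mu_i$ are as in Theorem \ref{thm:relative}. Implied constants do not depend on $K$ or $H$. Let
$$
\cZ:=\prod_{p>P}\Z/p^{H^2}\Z,
$$
with its uniform probability measure, and regard integers as elements of $\cZ$. A \emph{polynomial of height $D$} is a linear combination $F$ of characters $w\mapsto e(\theta w)$ of $\cZ$ whose frequencies $\theta\in\Q/\Z$ have denominator at most $D$. There are at most $D^2$ such frequencies, so $\|F\|_\infty\leq D^2\|F\|_1$. If $J$ is a progression whose difference is coprime to the denominators that occur, then summing geometric series gives
\begin{equation}\label{eq:equi}
\bigl|\E_{y\in J}F(y)-\E_{w\in\cZ}F(w)\bigr|\leq D^3\|F\|_1/|J|.
\end{equation}

A \emph{block of order $r$ and modulus $b$} is a product $I=\prod_iI_i$, where $b\leq\exp(rP^2)$ and $I_i$ is a progression of difference $b^{k_i}$ and length at least $M^{k_i}\exp(-rP^3)$. Only orders $r\leq n+1$ will occur. If $b'\leq\exp(P^2)$, then $I$ splits into blocks of order $r+1$ and modulus $bb'$, on each of which $x$ is constant modulo $b'$.

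A \emph{fibre system} $\phi$ on $I$ assigns to each $i\in[n]$ and each $x_{-i}$ a function $\phi_i(x_{-i};\cdot)$ on $\cZ$. Its corner average is
$$
\ang{\phi}(x):=\E_{u\in\cZ}\prod_i\phi_i(x_{-i};x_i+u^{k_i}).
$$

\begin{lemma}[Smoothing on a block]\label{lem:block}
Let $I$ be a block of order at most $n+1$ and modulus $b$. Let $\phi$ be a fibre system of polynomials of height $\exp(P)$, with denominators coprime to $b$ and with $L^{s_0}$-norms at most $1$. Suppose that for some $j$, every frequency of every $\phi_j(x_{-j};\cdot)$ has denominator at least $D$, where $D\geq1$. Then $\|\ang{\phi}\|_{L^2(I)}\ll D^{-c_0}$.
\end{lemma}

\begin{proof}
We may assume that $D\leq\exp(P)$, since otherwise $\phi_j=0$. Let $N:=\lceil\exp(P^2)\rceil$. All but a proportion $\exp(-P^4)$ of $I$ can be tiled by sets $a+\prod_ib^{k_i}\cdot[N^{k_i}]$. The remainder is negligible, as $|\ang{\phi}|\leq\exp(2nP)$.

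On one tile, write $x_i=a_i+b^{k_i}y_i$ and put $f_i(y):=\phi_i(x_{-i};x_i)$, allowing $y_i$ to range over $[2N^{k_i}]$. By \eqref{eq:equi},
$$
\E_{d\in[N]}\prod_if_i(y+d^{k_i}\ve_i)=\E_{d\in[N]}\prod_i\phi_i\bigl(x_{-i};x_i+(bd)^{k_i}\bigr)=\ang{\phi}(x)+O\bigl(\exp(O(P))/N\bigr).
$$
Applying \eqref{eq:equi} to $|\phi_i|^{s_0}$ shows that the fibres of $f_i$ have $L^{s_0}$-norm at most $2$. With H\"older's inequality this settles the case $D<2$. If $\theta$ has denominator at most $D/2$ and $\theta'$ is a frequency of $\phi_j$, then $\theta+b^{k_j}\theta'$ is non-zero in $\Q/\Z$. So the relevant exponential sums of $f_j$ are at most $\exp(O(P))$, and Lemma \ref{lem:smoothing} applies with $D/2$ in place of $D$.
\end{proof}

\section{A level-$d$ inequality}\label{sec:level}

Let $S$ be a finite set of primes exceeding $P$. Write $\pi(S):=\prod_{p\in S}p$ and $q_S:=\pi(S)^{H^2}$, and let $w_S$ denote the coordinates of $w\in\cZ$ indexed by $S$. A function on $\cZ$ is \emph{$S$-primitive} if it depends only on $w_S$ and has mean zero in each coordinate $p\in S$. The $\emptyset$-primitive functions are the constants. Every frequency of an $S$-primitive function has denominator divisible by $\pi(S)$. Fixing the coordinates $w_R$ turns an $S$-primitive function into an $(S\setminus R)$-primitive one.

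The next lemma is a weak form of the global hypercontractive inequality of \cite{KLLM}.

\begin{lemma}[Moment bound]\label{lem:moments}
Let $F=\sum_{|S|\leq h}F^S$ be a finite sum in which $F^S$ is $S$-primitive. Suppose that $\sum_{S\supset R}\E\bigl(|F^S|^2\mid w_R\bigr)\leq V^2$ for all $R$ and $w$. Then $\|F\|_s\leq(4s(h+1))^hV$ for every even $s\geq2$.
\end{lemma}

\begin{proof}
Expand $\E|F|^s$. A tuple $(S_1,\dots,S_s)$ contributes zero if some prime lies in exactly one $S_l$. Let $\zeta_p$ be independent variables equal to $2$ with probability $1/3$ and to $-1$ otherwise, so that $\E\zeta_p=0$ and $\E\zeta_p^l\geq1$ for $l\geq2$. Then
$$
\E|F|^s\leq\E_w\E_\zeta\Bigl(\sum_S|F^S(w)|\prod_{p\in S}\zeta_p\Bigr)^s\leq(6s)^{hs/2}\,\E_w\Bigl(\sum_S|F^S(w)|^2\Bigr)^{s/2}.
$$
The second step uses the classical bound $\|f\|_s\leq(3s)^{h/2}\|f\|_2$ for polynomials of degree at most $h$ in the $\zeta_p$ \cite[Theorem 10.21]{OD}.

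If $|U|\leq sh$, then grouping the sets $S$ according to $R=S\cap U$ gives
$$
\sum_S\E\bigl(|F^S|^2\mid w_U\bigr)\leq(sh+1)^hV^2 .
$$
Expand the power $s/2$ and sum over one set at a time, taking $U$ to be the union of the remaining sets. This gives $\|F\|_s\leq(6s(sh+1))^{h/2}V$, which suffices.
\end{proof}

Let $Q_*$ be the least power of two exceeding $\exp((3n+2)H/c_0)$. If $\pi(S)\leq Q_*$ then $|S|\leq H$, because $H$ is large. Call a family $(G^S)_{\pi(S)\leq Q_*}$ \emph{tame} if each $G^S$ is $S$-primitive and
\begin{equation}\label{eq:tame}
\sum_{S\supset R,\ |S|\leq h}\E\bigl(|G^S|^2\mid w_R\bigr)\leq H^{6(h+1)}\qquad\text{for all }R,\ w\text{ and }0\leq h\leq H .
\end{equation}

\begin{lemma}[Dominated functions are tame]\label{lem:tame}
Let $J$ be a cell in the $i$th coordinate, and let $g:J\to\C$ satisfy $|g|\leq\mu_i$. For $\pi(S)\leq Q_*$ define
\begin{equation}\label{eq:components}
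G^S(w):=\sum_\theta\bigl(\E_{y\in J}\,g(y)e(-\theta y)\bigr)e(\theta w),
\end{equation}
the sum being over those $\theta\in\Q/\Z$ whose denominator is a multiple of $\pi(S)$ and a divisor of $q_S$. Then $(G^S)$ is tame.
\end{lemma}

\begin{proof}
Fix $h$. Let $V^2$ be the largest value of the left side of \eqref{eq:tame}, attained at $(R,w)$. Let $F$ be obtained from $\sum_{S\supset R,\,|S|\leq h}G^S$ by fixing the coordinates in $R$ to be $w_R$. Then $\|F\|_2=V$, and Lemma \ref{lem:moments} gives $\|F\|_{2H}\leq(8H(h+1))^hV$.

Summing in \eqref{eq:components} over the part of $\theta$ that belongs to $R$, and using Parseval's identity, we find that
$$
V^2=\E_{y\in J}\,g(y)\overline{F(y)}\prod_{p\in R}\bigl(p^{H^2}1_{y\equiv w\ (\mathrm{mod}\ p^{H^2})}-1\bigr).
$$
On expanding the product we obtain at most $2^h$ terms. Each is at most $2\E_{y\in J'}\mu_i(y)|F(y)|$ in modulus, where $J'$ is the intersection of $J$ with a residue class modulo $q_{R'}$ for some $R'\subset R$. By H\"older's inequality, \eqref{eq:spread} and \eqref{eq:equi},
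$$
\E_{J'}\,\mu_i|F|\leq H\bigl(\exp(H)\,\E_{J'}|F|^{2H}\bigr)^{1/(2H)}\leq4H\|F\|_{2H}.
$$
Hence $V^2\leq8H(16H(h+1))^hV$, and so $V\leq H^{3(h+1)}$.
\end{proof}

When a parameter $Q\geq P$ is in use, we write $Y\lesssim Z$ for $Y\leq Q^{O(1/K)}Z$. Thus $H\lesssim1$, and $H^{|S|}\lesssim1$ whenever $\pi(S)\leq Q^{O(1)}$. For a tame family and $P\leq Q\leq Q_*$, the cases $R=S$ and $R=\emptyset$ of \eqref{eq:tame} give
\begin{equation}\label{eq:tame1}
\max_{\pi(S)\leq Q}\|G^S\|_\infty\lesssim1\qquad\text{and}\qquad\sum_{\pi(S)\leq Q}\|G^S\|_2^2\lesssim1 .
\end{equation}
If $\mathcal S$ is any collection of sets $S\supset R$ with $\pi(S)\leq Q$, then Lemma \ref{lem:moments} gives
\begin{equation}\label{eq:tame2}
\Bigl\|\sum_{S\in\mathcal S}G^S(w_R,\cdot)\Bigr\|_s\lesssim1\qquad\text{for all }w_R\text{ and all even }s\leq H^2 .
\end{equation}

\section{A single modulus on each fibre}\label{sec:single}

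Given a block $I$ and $\Omega\subset I$, we call $\E_{x\in I}\,\mu(x)1_\Omega(x)$ the \emph{measure} of $\Omega$. We use the same word for subsets of partial products of the $I_i$. By \eqref{eq:spread}, each $I_i$ has measure at most $H$.

\begin{proposition}[Relative smoothing for primitive functions]\label{prop:single}
For $0\leq r\leq n$ and $0<\eta<1$ there exists $c=c(r,\eta)>0$ such that the following holds once $K$ is large in terms of $\eta$. Let $I$ be a block of order $n-r+1$ and modulus $b$, and let $P\leq Q\leq\exp(H^{n-r+2})$. Let $\phi$ be a 1-bounded fibre system in which $\phi_i(x_{-i};\cdot)$ is $S_i(x_{-i})$-primitive, where $\pi(S_i(x_{-i}))$ is at most $Q$ and coprime to $b$. Suppose that for all but at most $r$ indices $i$, we have $\phi_i=1$ and $S_i=\emptyset$ identically. Then the set
$$
\Omega_0:=\Bigl\{x\in I:\ \max_i\pi(S_i(x_{-i}))\geq Q^\eta,\ \ |\ang{\phi}(x)|\geq Q^{-c}\Bigr\}
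$$
has measure at most $Q^{-c}$.
\end{proposition}

\begin{proof}
We induct on $r$, proving the statement for all admissible weights $\mu_i$ at once. If $r=0$ then $\Omega_0$ is empty. For $r\geq1$, choose $\eta_n>0$ small in terms of $\eta$. Then choose $\eta_{n-1},\dots,\eta_0>0$ in turn so that
\begin{equation}\label{eq:hierarchy}
7\eta_{j-1}<\min\{\eta_j,\ c(r-1,\eta_j/n)\},
\end{equation}
and put $c:=\eta_0$. We take $K$ large in terms of all these constants. Suppose that $\Omega_0$ has measure greater than $Q^{-c}$.

Call $j$ \emph{inactive} if $\phi_j=1$ and $S_j=\emptyset$ identically. For inactive $j$ we may freeze $x_j$, in all the $\phi_i$ and $S_i$, at the value for which the slice of $\Omega_0$ is largest. This does not decrease the measure of $\Omega_0$. So we may assume that the system does not depend on the inactive coordinates.

Put $U(x):=\bigcup_iS_i(x_{-i})$. We shall construct sets $\Omega_0\supset\Omega_1\supset\dots\supset\Omega_n$ such that $\Omega_j$ has measure at least $Q^{-3\eta_j}$, and $U$ is constant on the intersection of $\Omega_j$ with each line in direction $\ve_j$. Suppose that $\Omega_{j-1}$ is given. If $j$ is inactive, take $\Omega_j=\Omega_{j-1}$. Assume from now on that $j$ is active.

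\smallskip
\emph{Step 1: a kernel on each line.} Let $\Lambda:=H^{n+3}$. On each line $x_{-j}$ that meets $\Omega_{j-1}$ in positive measure, choose a set of primes $R=R(x_{-j})$ maximising
$$
\Lambda^{|R|}\,\E_{x_j\in I_j}\,\mu_j(x_j)1_{\Omega_{j-1}}(x)1_{U(x)\supset R}.
$$
Let $\Omega'$ consist of the points of $\Omega_{j-1}$ on these lines for which $U(x)\supset R(x_{-j})$, and call $U(x)\setminus R(x_{-j})$ the \emph{petal} of $x$. As $\pi(R)\leq Q^n$, comparison with the empty set shows that $\Omega'$ has measure $\gtrsim Q^{-3\eta_{j-1}}$. By maximality, on each line any given prime lies in the petal for at most a proportion $1/\Lambda$ of $\Omega'$, by measure.

Call a petal \emph{large} if the product of its primes is at least $Q^{\eta_j}$. Call a line \emph{rich} if large petals account for at least half of the measure of $\Omega'$ on it. Suppose that the lines which are not rich carry at least half of $\Omega'$. There are at most $Q^{\eta_j}$ petals that are not large, and on each such line we keep only the most popular one. The resulting set $\Omega_j$ has measure $\gtrsim Q^{-3\eta_{j-1}-\eta_j}$, and so has the required properties.

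\smallskip
\emph{Step 2: rich lines contradict the induction hypothesis.} Suppose instead that rich lines carry at least half of $\Omega'$. Put $t:=\lceil n/\eta_{j-1}\rceil\geq2$. On a rich line, sample $t$ points independently from the part of $\Omega'$ with large petals, according to $\mu_j$. Petals have at most $nH^{n+2}$ elements, so they are pairwise disjoint with probability at least $1-2t^2n/H\geq1/2$.

Apply H\"older's inequality in $x_{-j}$. Then fix the $j$th coordinates $z_1,\dots,z_t$ of the sampled points, and fix one of the at most $Q^n$ values of $R$. We obtain a set of $x_{-j}$, of measure at least $Q^{-n-4t\eta_{j-1}}$, for which $R(x_{-j})=R$ and the points $x^{(l)}:=(x_{-j},z_l)$ lie in $\Omega'$ and have large, pairwise disjoint petals. For such $x_{-j}$ the set $S_j(x_{-j})$ lies in every $U(x^{(l)})$, and hence in $R$.

In the average $\ang{\phi}(x^{(l)})$, condition on $u_R=v$. For at least a proportion $Q^{-c}/2$ of the values $v$, the conditional average has modulus at least $Q^{-c}/2$. We may therefore fix $v_1,\dots,v_t$ such that $v_l$ has this property at $x^{(l)}$ for all $l$, on a set of $x_{-j}$ of measure at least $Q^{-n-6t\eta_{j-1}}\geq Q^{-7t\eta_{j-1}}$.

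Replace $\mu_j$ by the admissible weight $1$, and regard this set as a subset of $I$ that is independent of $x_j$. Split $I$ into blocks of modulus $bq_R$, and pass to a block $I'$ in which the measure of the set is no smaller. On $I'$ each $x_i$ is constant modulo $q_R$. So we can define a fibre system $\psi$ on $I'$ by $\psi_j:=1$ and, for $i\neq j$,
$$
\psi_i(x_{-i};w):=\prod_{l=1}^t\phi_i\bigl(x^{(l)}_{-i};\,(x_i+v_l^{k_i})_R,\,w_{R^c}\bigr),\qquad T_i(x_{-i}):=\bigcup_{l=1}^t\bigl(S_i(x^{(l)}_{-i})\setminus R\bigr).
$$
If this union is not disjoint, we set $\psi_i(x_{-i};\cdot):=0$ and $T_i(x_{-i}):=\emptyset$ instead. Put $T_j:=\emptyset$ and $Q':=Q^t$. Then $\psi_i$ is 1-bounded and $T_i$-primitive, $\pi(T_i)$ is at most $Q'$ and coprime to $bq_R$, and at most $r-1$ indices are active. Also $Q'\leq\exp(H^{n-r+3})$.

On our set the petals are disjoint, so $\ang{\psi}$ factorises into $t$ averages. These are the conditional averages above, except that the factors $\phi_j$ are missing. Those factors are constants of modulus at most $1$, since $S_j\subset R$. Therefore
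$$
|\ang{\psi}|\geq Q'^{-2c}\qquad\text{and}\qquad\max_i\pi(T_i)\geq Q'^{\eta_j/n}
$$
on a set of measure at least $Q'^{-7\eta_{j-1}}$. By \eqref{eq:hierarchy} this contradicts the induction hypothesis. The construction of $\Omega_n$ is complete.

\smallskip
\emph{Step 3: a fixed modulus.} Let $x,x'$ be independent with law proportional to $\mu$ on $I$. By $n$ applications of the Cauchy--Schwarz inequality, all $2^n$ points of $\prod_i\{x_i,x_i'\}$ lie in $\Omega_n$ with probability at least $\Pr(x\in\Omega_n)^{2^n}$. When they do, $U(x)=U(x')$. Fixing $x'$ and pigeonholing, we find a set of primes $U$, an index $j$ and a set $\Omega\subset\Omega_0$ of measure at least $Q^{-O(\eta_n)}$ on which $U(x)=U$ and $\pi(S_j(x_{-j}))\geq Q^\eta$. Redefine $\phi_i(x_{-i};\cdot)$ to be zero if $S_i\not\subset U$, or if $i=j$ and $\pi(S_j)<Q^\eta$. This does not change $\ang{\phi}$ on $\Omega$.

For each $i$ and each residue class modulo $q_U$, independently choose an element of $I_i$ in that class, with probability proportional to $\mu_i$. If $\mu_i$ vanishes on the class, choose arbitrarily. Let $\rho:I\to I$ replace each coordinate by the chosen element of its class. Each class meets $I_i$ in a progression to which \eqref{eq:spread} applies, so
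$$
\E_\rho\E_{x\in I}1_\Omega(\rho(x))\geq H^{-n}\,\E_{x\in I}\,\mu(x)1_\Omega(x)\geq Q^{-O(\eta_n)}.
$$
The fibre system $\tilde\phi_i(x_{-i};\cdot):=\phi_i(\rho(x)_{-i};\cdot)$ satisfies $\ang{\tilde\phi}(x)=\ang{\phi}(\rho(x))$, because all its functions have period $q_U$. Hence $\|\ang{\tilde\phi}\|_{L^2(I)}\geq Q^{-O(\eta_n)}$ for some $\rho$. On the other hand, Lemma \ref{lem:block} bounds this norm by $O(Q^{-c_0\eta})$. This is a contradiction if $\eta_n$ is small enough.
\end{proof}

\section{Many moduli on each fibre}\label{sec:many}

We begin with a lemma about multilinear polynomials of low degree.

\begin{lemma}[Splitting lemma]\label{lem:split}
Let $h,t\geq1$ be integers and put $\sigma:=t(h+1)$. Let $a_U$ be complex numbers with non-zero sum, indexed by the subsets of size at most $h$ of a finite set $\mathcal P$. Then there exist $\theta\in\{l/(2\sigma):1\leq l\leq h+1\}$ and a set $R$, contained in some $U$ with $a_U\neq0$, with the following property. Form disjoint random sets $B_1,\dots,B_t$ by treating the elements of $\mathcal P$ independently, each being placed in $B_l$ with probability $\theta$ for every $l$. Then
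$$
\E\prod_{l=1}^t\Bigl|\sum_{R\subset U\subset R\cup B_l}a_U\Bigr|^2\geq\Bigl(\sigma^{-O(h)}\Bigl|\sum_Ua_U\Bigr|\Bigr)^{2t}.
$$
\end{lemma}

\begin{proof}
By Lagrange interpolation at the $h+1$ permitted points, we can choose $\theta$ with $|\sum_Ua_U\theta^{|U|}|\geq\sigma^{-O(h)}|\sum_Ua_U|$. Put
$$
\partial_S:=\sum_{U\supset S}a_U\theta^{|U|},\qquad m_j:=\sum_{|S|=j}|\partial_S|^2,\qquad\Lambda:=24t\sigma .
$$
Choose $j$ to maximise $(4h\Lambda)^jm_j$. Call a set $S$ of size $j$ \emph{stable} if
$$
\sum_{T\neq\emptyset,\ T\cap S=\emptyset}\Lambda^{|T|}|\partial_{S\cup T}|^2\leq|\partial_S|^2 .
$$
The left side, summed over all $S$ of size $j$, is at most $\sum_{i\geq1}(h\Lambda)^im_{j+i}\leq m_j/3$. So the stable sets carry at least half of $m_j$. Choose $R$ to maximise $\Lambda^{|R|}Z(R)$, where
$$
Z(R):=\sum_{S\supset R,\ S\text{ stable}}|\partial_S|^2 .
$$
Then $Z(R)\geq\sigma^{-O(h)}|\partial_\emptyset|^2>0$, and in particular $R$ lies in some $U$ with $a_U\neq0$. If a stable $S\supset R$ is drawn with probability $|\partial_S|^2/Z(R)$, then each element outside $R$ lies in $S$ with probability at most $1/\Lambda$. Call a tuple $(S_1,\dots,S_t)$ of stable supersets of $R$ a \emph{sunflower} if the sets $S_l\setminus R$ are pairwise disjoint. It follows that
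\begin{equation}\label{eq:sunflowers}
\sum_{\text{sunflowers}}\ \prod_l|\partial_{S_l}|^2\geq(1-t^2h/\Lambda)Z(R)^t\geq\tfrac12Z(R)^t .
\end{equation}

Generate the $B_l$ in two stages. First form disjoint sets $B_l'$ using the probability $2\theta\leq1/t$. Then take independent uniform signs $\eps_p$ and put $B_l:=\{p\in B_l':\eps_p=1\}$. With $y_{l,p}:=1_{p\in B_l'}/(2\theta)$, we have
$$
\theta^{|R|}\sum_{R\subset U\subset R\cup B_l}a_U=\sum_{U\supset R}a_U\theta^{|U|}\prod_{p\in U\setminus R}y_{l,p}(1+\eps_p)=\sum_{S\supset R}Y_{l,S}\prod_{p\in S\setminus R}y_{l,p}\eps_p,
$$
where
$$
Y_{l,S}:=\sum_{U\supset S}a_U\theta^{|U|}\prod_{p\in U\setminus S}y_{l,p}=\sum_{T\cap S=\emptyset}\partial_{S\cup T}\prod_{p\in T}(y_{l,p}-1).
$$
Once the $B_l'$ are fixed, different values of $l$ involve disjoint sets of signs. Averaging over the signs, we see that the expectation in the lemma is at least
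\begin{equation}\label{eq:signs}
\sum_{\text{sunflowers}}\E\prod_l1_{S_l\setminus R\subset B_l'}\,|Y_{l,S_l}|^2 .
\end{equation}

Fix a sunflower and condition on the event that $S_l\setminus R\subset B_l'$ for all $l$. This event has probability at least $\sigma^{-ht}$. Fix $l$, and let $V$ be the union of the sets $S_{l'}\setminus R$ with $l'\neq l$, so that $|V|\leq\sigma$. For $p\in V$ we have $y_{l,p}-1=-1$. For $p\notin V\cup S_l$ the variables $y_{l,p}-1$ are independent, with mean zero and variance at most $\sigma$. Use the triangle inequality in $T\cap V$, orthogonality in $T\setminus V$, and then the Cauchy--Schwarz inequality. This gives
$$
\E|Y_{l,S_l}-\partial_{S_l}|^2\leq\Bigl(\sum_{T'\subset V}\sigma^{-|T'|}\Bigr)\sum_{T\neq\emptyset,\ T\cap S_l=\emptyset}\sigma^{|T|}|\partial_{S_l\cup T}|^2\leq\frac{3\sigma}{\Lambda}|\partial_{S_l}|^2=\frac{|\partial_{S_l}|^2}{8t}.
$$
By Chebyshev's inequality, with conditional probability at least $1/2$ we have $|Y_{l,S_l}|\geq|\partial_{S_l}|/2$ for every $l$. By \eqref{eq:sunflowers}, the quantity \eqref{eq:signs} is therefore at least $\frac14\sigma^{-ht}(Z(R)/4)^t$.
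\end{proof}

\begin{proposition}[Relative smoothing for tame families]\label{prop:many}
There exists $c_2>0$ with the following property. Let $I$ be a block of order $1$ and modulus $W$. For each $i$ and $x_{-i}$, let $(G_i^S(x_{-i};\cdot))_S$ be a tame family, and put $G_i:=\sum_SG_i^S$. Then
$$
\E_{x\in I}\,\mu(x)\Bigl|\ang{G}(x)-\prod_iG_i^\emptyset(x_{-i})\Bigr|\leq P^{-c_2}.
$$
\end{proposition}

\begin{proof}
For $\mathbf S=(S_1,\dots,S_n)$, let $E_{\mathbf S}(x)$ be the corner average of $(G_1^{S_1},\dots,G_n^{S_n})$. Fix powers of two $1\leq Q_1,\dots,Q_n\leq Q_*$, and consider only those $\mathbf S$ with $Q_i/2<\pi(S_i)\leq Q_i$ for all $i$. Let $\Phi:=\sum_{\mathbf S}E_{\mathbf S}$ and $Q:=\max_iQ_i$. The case $Q=1$ gives $\prod_iG_i^\emptyset$, and the sum is empty if $1<Q<P$. There are $O((\log Q)^n)$ choices of the $Q_i$ for each $Q\geq P$. So it is enough to prove that
\begin{equation}\label{eq:dyadic}
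\E_{x\in I}\,\mu(x)|\Phi(x)|\leq Q^{-c}\qquad(Q\geq P),
\end{equation}
with $c>0$ independent of $K$.

Let $c_1:=c(n,1/2)$ be as in Proposition \ref{prop:single}, and put $\eta:=c_1/(10n^2k)$. Define
$$
\cE:=\bigl\{x\in I:\ \max_{\mathbf S}|E_{\mathbf S}(x)|\geq Q^{-2n\eta}\bigr\}.
$$
Since $\mu\leq\exp(nH)$, H\"older's inequality shows that for any $\Omega\subset I$,
\begin{equation}\label{eq:holder}
\E_I\,\mu1_\Omega|\Phi|\ll(\E_I\,\mu1_\Omega)^{1-1/(2H)}\,\|1_\Omega\Phi\|_{L^{2H}(I)}.
\end{equation}

\smallskip
\emph{Step 1: the contribution of $\cE$.} Let $p>P$ and let $u$ be uniform in $\Z_p$. On the elements of valuation $jk_i$, the law of $u^{k_i}$ has density at most $kp^{j(k_i-1)}$, and elsewhere it has density zero. Summing over $j$ shows that this density has $L^{2k/(2k-1)}$-norm at most $2k$. The same is then true modulo $p^{H^2}$. By H\"older's inequality and \eqref{eq:tame1}, for every $i$ we have
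$$
|E_{\mathbf S}(x)|\lesssim\E_u\bigl|G_i^{S_i}(x_{-i};x_i+u^{k_i})\bigr|\lesssim\|G_i^{S_i}(x_{-i};\cdot)\|_{2k}\lesssim\|G_i^{S_i}(x_{-i};\cdot)\|_2^{1/k}.
$$
Using \eqref{eq:tame1} again, we see that if $|E_{\mathbf S}(x)|\geq Q^{-2n\eta}$, then $S_i$ belongs to a list of at most $Q^{5nk\eta}$ sets that depends only on $x_{-i}$.

Enumerate each list. A choice of one position for each $i$ defines a fibre system, where we use the zero function if a list is too short. After division by $Q^{O(1/K)}$, this system satisfies the hypotheses of Proposition \ref{prop:single} with $r=n$. Also $\max_i\pi(S_i)\geq Q^{1/2}$. Summing over the positions, we find that $\cE$ has measure at most $Q^{5n^2k\eta-c_1}=Q^{-c_1/2}$.

By H\"older's inequality, \eqref{eq:equi}, and \eqref{eq:tame2} with $s=2nH$, we have $\|\Phi\|_{L^{2H}(I)}\lesssim1$. So \eqref{eq:holder} shows that $\cE$ contributes $\lesssim Q^{-c_1/4}$ to \eqref{eq:dyadic}.

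\smallskip
\emph{Step 2: splitting.} Put $t:=H$ and $h:=n\lfloor\log Q/\log P\rfloor$, so that $(t(h+1))^{O(h)}\lesssim1$. For each $x$ with $\Phi(x)\neq0$, apply Lemma \ref{lem:split} to
$$
a_U(x):=\sum_{S_1\cup\dots\cup S_n=U}E_{\mathbf S}(x).
$$
The resulting pair $(\theta,R)$ depends on $x$, but takes at most $(h+1)Q^n$ values. Summing over these values, and then taking the worst outcome of the random sets, we obtain
\begin{equation}\label{eq:amplified}
\|1_{I\setminus\cE}\Phi\|_{L^{2t}(I)}\lesssim Q^{n/(2t)}\max_{R,B_1,\dots,B_t}\Bigl\|1_{I\setminus\cE}\prod_{l=1}^t\Phi_l\Bigr\|_{L^2(I)}^{1/t},\qquad\Phi_l:=\sum_{R\subset U\subset R\cup B_l}a_U .
\end{equation}
Here $\pi(R)\leq Q^n$, the $B_l$ are disjoint, and none of these sets depends on $x$.

Decompose $\Phi_l=\sum_{\mathbf R}\Phi_{l,\mathbf R}$ according to $\mathbf R=(S_1\cap R,\dots,S_n\cap R)$. This runs over the $\lesssim1$ tuples $(R_1,\dots,R_n)$ with union $R$. Each $\Phi_{l,\mathbf R}$ is the corner average of the functions
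$$
F_{i,l,\mathbf R}:=\sum_{\substack{Q_i/2<\pi(S)\leq Q_i\\ S\cap R=R_i,\ S\setminus R\subset B_l}}G_i^S .
$$
Call $\mathbf R$ \emph{long at $i$} if $Q_i/\pi(R_i)>Q^\eta$, and \emph{short} if it is not long at any $i$. A short $\mathbf R$ involves at most $Q^{n\eta}$ tuples $\mathbf S$. So outside $\cE$, the short terms contribute $\lesssim Q^{-n\eta}$ to $\Phi_l$.

\smallskip
\emph{Step 3: a product of long terms.} Let $\mathcal L\subset[t]$ and choose a long $\mathbf R_l$ for each $l\in\mathcal L$. We claim that
\begin{equation}\label{eq:long}
\Bigl\|\prod_{l\in\mathcal L}\Phi_{l,\mathbf R_l}\Bigr\|_{L^2(I)}\leq Q^{O(t/K)-c_0\eta|\mathcal L|/n}.
\end{equation}
By Minkowski's inequality, it suffices to prove this after fixing $u_R=v_l$ in the $l$th factor. It also suffices to prove it on each block of order $2$ and modulus $Wq_R$ in a partition of $I$. On such a block, the disjointness of the $B_l$ shows that the product equals $\ang{\psi}$ for the fibre system
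$$
\psi_i(x_{-i};w):=\prod_{l\in\mathcal L}F_{i,l,\mathbf R_l}\bigl(x_{-i};\,(x_i+v_l^{k_i})_R,\,w_{R^c}\bigr).
$$
The factors depend on disjoint sets of coordinates, so \eqref{eq:tame2} gives $\|\psi_i\|_{s_0}\leq Q^{O(t/K)}$. The denominators of $\psi_i$ are coprime to $Wq_R$, and are at most $Q^{tH^2}\leq\exp(P)$. For some $j$, at least $|\mathcal L|/n$ of the $\mathbf R_l$ are long at $j$. Every frequency of $\psi_j$ then has denominator at least $(Q^\eta/2)^{|\mathcal L|/n}$. Now \eqref{eq:long} follows from Lemma \ref{lem:block}.

Expanding $\prod_l\Phi_l$ into short and long terms, we conclude that the maximum in \eqref{eq:amplified} is $\lesssim Q^{-c_0\eta/n}$. By \eqref{eq:holder}, the set $I\setminus\cE$ contributes $\lesssim Q^{n/(2H)-c_0\eta/n}$ to \eqref{eq:dyadic}. As $K$ and $H$ are large, this proves \eqref{eq:dyadic}.
\end{proof}

\section{The relative inverse theorem}\label{sec:relative}

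\begin{proof}[Proof of Theorem \ref{thm:relative}]
For each $i$, each $x_{-i}$ and each cell $J$, Lemma \ref{lem:tame} associates a tame family to the restriction of $g_i(x_{-i},\cdot)$ to $J$. Let $G_{i,J}(x_{-i};\cdot)$ be its sum. Its constant term is the value of $g_i^\flat$ on $J$. Writing $J_i(y)$ for the cell that contains $y$, put
$$
g_i^\sharp(x):=G_{i,J_i(x_i)}(x_{-i};x_i).
$$

\smallskip
\emph{Step 1: replacing $g_i$ by $g_i^\sharp$.} By \eqref{eq:tame2} and \eqref{eq:equi}, the fibres of $g_i^\sharp$ have $L^{s_0}$-norm at most $Q_*^{O(1/K)}\leq\exp(H)$ on each cell. By \eqref{eq:tame1}, $|g_i^\sharp|\leq\exp(O(H))$.

Let $\theta$ have denominator at most $Q_*$. Since $Q_*\leq2^{H^2}$, we can write $\theta=\theta'+\theta''$, where the denominator of $\theta'$ divides $W$ and $-\theta''$ is one of the frequencies in \eqref{eq:components}. The phase $e(\theta'y)$ is constant on cells. So by \eqref{eq:equi}, the mean of $(g_i-g_i^\sharp)(x_{-i},y)e(\theta y)$ over a cell is at most $\exp(-P)$ in modulus. Any interval is a union of cells and at most $2(M/W)^{k_i}$ further points. As $W\geq2^{H^2}$, the sum over any interval in $[2M^{k_i}]$ is at most $M^{k_i}/Q_*$ in modulus.

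We now telescope and apply Lemma \ref{lem:smoothing} with $N=M$ and $D=Q_*$. Replacing all the $g_i$ by the $g_i^\sharp$ changes the left side of \eqref{eq:relative} by
$$
\ll\exp(nH)\cdot(2\exp(H))^n\,Q_*^{-c_0}\leq\exp(-H).
$$

\smallskip
\emph{Step 2: replacing $d$ by $u$.} For fixed $x$, the interval $[M]$ splits into at most $W^{3k}$ progressions of difference $W^k$, on each of which all the cells $J_i(x_i+d^{k_i})$ are constant. Apply \eqref{eq:equi} on each progression. This gives
$$
\E_{d\in[M]}\prod_ig_i^\sharp(x+d^{k_i}\ve_i)=\E_{d\in[M]}\E_{u\in\cZ}\prod_iG_{i,J_i(x_i+d^{k_i})}(x_{-i};x_i+u^{k_i})+O\Bigl(\frac{W^{3k}\exp(O(P))}{M}\Bigr).
$$
The error remains negligible after multiplication by $\mu$.

\smallskip
\emph{Step 3: the main term.} Fix $d$. The sets $\prod_i(J_i-d^{k_i})$, where the $J_i$ are cells, partition $\Z^n$ into blocks of order $1$ and modulus $W$. Those that meet $B(M)$ have total size at most $2|B(M)|$. On each of them, Proposition \ref{prop:many} lets us replace the average over $u$ by $\prod_ig_i^\flat(x+d^{k_i}\ve_i)$. The total error is $O(P^{-c_2})$, and \eqref{eq:relative} follows with $c=c_2/2$.
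\end{proof}

\section{Energy increment and a popular difference}\label{sec:popular}

The strategy of this section is the energy increment of \cite{PPS}, phrased with conditional expectations as in \cite{GMZ}.

\begin{proof}[Proof of Theorem \ref{thm:popular}]
Fix $K\geq2n+6$ so large that Theorem \ref{thm:relative} holds with error at most $H^{-2}$. Define $P$ and $W$ as there, and take $C\geq6K$ sufficiently large. We may assume that $\delta>0$. Put
$$
\mu_i:=\xi_i^{-1}1_{X_i},\qquad\mu_{-i}(x):=\prod_{l\neq i}\mu_l(x_l),\qquad g_i(x):=\mu_i(x_i)1_A(x).
$$
Write $\int f:=(N_1\cdots N_n)^{-1}\sum_{x\in\Z^n}f(x)$. We must find $d\in[M]$ such that
\begin{equation}\label{eq:goal}
\int\mu(x)1_A(x)\prod_ig_i(x+d^{k_i}\ve_i)\geq\delta^{n+1}-H^{-1}.
\end{equation}

Let $m$ be the largest integer with $W^{2m+1}\leq M$. For $0\leq j\leq2P$, partition the $i$th copy of $\Z$ by the intervals $(aW^{(2m-j)k_i},(a+1)W^{(2m-j)k_i}]$ and by the residue classes modulo $W^{jk_i}$. Call the parts \emph{$j$-cells}. They are progressions of length $M_j^{k_i}$, where $M_j:=W^{2(m-j)}\geq M\exp(-P^3)$, and these partitions are nested. The $0$-cells that meet $[N_i]$ have total length at most $(1+1/W)N_i$.

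Let $g_i^{(j)}$ be obtained from $g_i$ by averaging the $i$th variable over its $j$-cell. By \eqref{eq:sieve} we have $0\leq g_i^{(j)}\leq H$. The energy $\sum_i\int\mu_{-i}|g_i^{(j)}|^2$ is therefore at most $nH$, and it is non-decreasing in $j$. So for some $j\leq2P-2$ it increases by at most $nH/P$ between $j$ and $j+2$. By Pythagoras' theorem and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:flat}
\int\mu_{-i}\bigl|g_i^{(j+2)}-g_i^{(j)}\bigr|\ll(H/P)^{1/2}\qquad\text{for all }i .
\end{equation}

Average the left side of \eqref{eq:goal} over $d\in W^{j+1}\cdot[M_{j+1}]\subset[M]$. A product of $(j+1)$-cells is an affine image of $B(M_{j+1})$. In these coordinates $d$ ranges over $[M_{j+1}]$, the $(j+2)$-cells are the cells of Theorem \ref{thm:relative}, and \eqref{eq:sieve} implies \eqref{eq:spread}. So we may replace each $g_i$ by $g_i^{(j+2)}$, at a cost of $O(H^{-2})$.

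Next we replace $g_i^{(j+2)}(x+d^{k_i}\ve_i)$ by $g_i^{(j)}(x+d^{k_i}\ve_i)$, one index at a time. As a function of $x_i$, the difference is constant on translates of $(j+2)$-cells, and $\mu_i$ has mean at most $H$ on each of these. By \eqref{eq:flat} the cost is $O(H^n(H/P)^{1/2})=O(H^{-2})$.

Finally, $x_i$ and $x_i+d^{k_i}$ lie in the same $j$-cell unless $x_i$ is in the last proportion $W^{-k_i}$ of its interval. The exceptional $x_i$ form a union of $(j+1)$-cells, so they contribute $O(H^{n+1}/W)$. Hence our average equals
$$
\int\mu1_A\prod_ig_i^{(j)}+O(H^{-2}).
$$

We have $\int\mu1_A=\delta$, and
$$
\E_{x\in A}\frac1{g_i^{(j)}(x)}=\frac1\delta\int\mu_{-i}1_{g_i^{(j)}>0}\leq\frac{1+1/W}{\delta}.
$$
Two applications of Jensen's inequality now give
$$
\int\mu1_A\prod_ig_i^{(j)}\geq\delta\exp\Bigl(\sum_i\E_{x\in A}\log g_i^{(j)}(x)\Bigr)\geq\delta^{n+1}(1+1/W)^{-n}.
$$
Thus \eqref{eq:goal} holds for some $d$.
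\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:primes}]
Take $N_i=N$, $X_i=\mathbb P_N$, $M=\lfloor N^{1/k}\rfloor$ and $H=\lceil(\log N)^{1/(2C)}\rceil$. For large $N$ we have $\xi_i\geq1/\log N\geq\exp(-H)$. A progression $J$ as in \eqref{eq:sieve} has length at least $N^{1/(2k)}$ and difference $q\leq\exp(H^C)$. The Brun--Titchmarsh inequality \cite{MV} shows that it contains
$$
\ll\frac q{\varphi(q)}\cdot\frac{|J|}{\log|J|}\ll(\log H)\,\xi_i|J|
$$
primes. So \eqref{eq:sieve} holds, and Theorem \ref{thm:popular} applies.
\end{proof}

\section{Obtaining the density bound}\label{sec:density}

It remains to arrange \eqref{eq:sieve} for arbitrary sets. We maximise the relative density with small penalties for size, in the spirit of the spreadness arguments of \cite{KeLM}.

\begin{proof}[Proof of Theorem \ref{thm:density}]
Let $C$ be as in Theorem \ref{thm:popular}, let $c$ be small in terms of $C$, and let $N$ be large. Put $X:=\prod_iX_i$, and suppose that $|A|=\delta|X|$ with $\delta\geq(\log N)^{-c}$. We show that $A$ contains a corner. Set
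$$
L:=(n+1)(\log N)^c,\quad H:=\lceil(\log N)^{(n+2)c}\rceil,\quad\eta:=1/L,\quad\eta':=\eta/(4H^C),\quad M_0:=\lfloor N^{1/k}\rfloor .
$$
A \emph{grid of size $M$} is a set $\Gamma=a+\prod_iq^{k_i}\cdot[M^{k_i}]$ with $q\geq1$. Given a grid of size $M\leq M_0$ and a non-empty product set $Y\subset X\cap\Gamma$, write
$$
\alpha(Y):=\frac{|A\cap Y|}{|Y|},\qquad\Psi(Y,\Gamma):=\alpha(Y)\Bigl(\frac{|Y|}{|\Gamma|}\Bigr)^{\eta}\Bigl(\frac M{M_0}\Bigr)^{\eta'}.
$$

Cover $[N]^n$ by disjoint translates of $B(M_0)$, of total size at most $2^nN^n$. Those in which $X$ has density less than $\exp(-L)$ contain at most half of $A$. So one of the others gives $\Psi\geq\delta/6$. The function $\Psi$ takes finitely many values, and we choose $(Y,\Gamma)$ to maximise it. With $\alpha:=\alpha(Y)$ and $\xi:=|Y|/|\Gamma|$, we then have
$$
\alpha\geq\delta/6,\qquad\xi\geq(\delta/6)^L\geq\exp(-H),\qquad M\geq M_0\exp(-4H^{C+1})\geq\exp(4H^C).
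$$
Identify $\Gamma$ with $B(M)$. A corner with parameter $d$ in these coordinates is a corner with parameter $qd$ in the original ones. Write $Y=\prod_iY_i$, and let $\xi_i\geq\xi$ be the density of $Y_i$ in $[M^{k_i}]$. Since $\alpha^{n+1}>1/H$, Theorem \ref{thm:popular} produces a corner in $A$ as soon as the $Y_i$ satisfy \eqref{eq:sieve}.

Suppose that \eqref{eq:sieve} fails for $Y_j$ and a progression $J$ of difference $r$. Put $M':=\lfloor M\exp(-3H^C)\rfloor$. All but $(rM')^{k_j}\leq\xi_j|J|$ points of $J$ can be partitioned into progressions of difference $r^{k_j}$ and length $M'^{k_j}$. On one of these, say $J'$, the set $Y_j$ has density at least $H\xi_j/2$. Let $Y':=\{x\in Y:x_j\in J'\}$ and $s:=|Y'|/|Y|$.

The set $Y\setminus Y'$ is again a product, so maximality gives $|A\cap(Y\setminus Y')|\leq\alpha(1-s)^{1-\eta}|Y|$. Since $(1-s)^{1-\eta}\leq1-(1-\eta)s$, it follows that
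\begin{equation}\label{eq:lower}
\alpha(Y')\geq(1-\eta)\alpha\geq\exp(-2\eta)\alpha .
\end{equation}

For each $i\neq j$, cover $[M^{k_i}]$ by disjoint progressions of difference $r^{k_i}$ and length $M'^{k_i}$, of total length at most $2M^{k_i}$. Together with $J'$, these give grids $\Gamma_l$ of size $M'$ that cut $Y'$ into product sets $Y^{(l)}$. We discard the empty ones. Then $\sum_l|\Gamma_l|\leq2^n|Y'|/(H\xi)$. As $(M/M')^{\eta'}\leq3^\eta$, maximality gives
$$
\alpha(Y^{(l)})\leq\alpha\bigl(3\xi|\Gamma_l|/|Y^{(l)}|\bigr)^\eta .
$$
Average this with the weights $|Y^{(l)}|/|Y'|$ and use concavity. We obtain $\alpha(Y')\leq(3\cdot2^n/H)^\eta\alpha$, which contradicts \eqref{eq:lower} because $H$ is large.
\end{proof}

\appendix
\section{Notation}\label{sec:notation}

\subsection{Standard conventions}
We write $\ve_1,\dots,\ve_n$ for the standard basis of $\Z^n$, and $e(\theta):=\exp(2\pi i\theta)$. The length of a progression is its number of terms. Inclusions need not be strict. The symbol $\E$ denotes an average, and all $L^s$-norms are taken with respect to probability measure. We write $Y\ll Z$ or $Y=O(Z)$ if $|Y|\leq CZ$ for a constant $C$ depending only on $k_1,\dots,k_n$.

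\subsection{Local conventions}
The tuple $x_{-i}$ is $x$ with its $i$th coordinate deleted, and $(x_{-i},y)$ is the point obtained by inserting $y$ in that place. Cells are defined in Theorem \ref{thm:relative}. The space $\cZ$, blocks, fibre systems and $\ang{\phi}$ are defined in \S\ref{sec:smoothing}. Primitive functions, tame families, $\pi(S)$, $q_S$, $Q_*$ and $\lesssim$ are defined in \S\ref{sec:level}.

\end{document}
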